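\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\I{{\mathcal I}}
\DeclareMathOperator{\Reg}{Reg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}

\begin{document}

\title{Expanding polynomial maps: An Elekes--R\'onyai theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish the following dichotomy. Let $d\ge2$ and let $F:(\R^k)^d\to\R^m$ be a polynomial map whose derivative in each of the $d$ vector variables has generic rank $k$. Exactly one of two alternatives occurs.\\
(i) Any $n$-point sets $A_1,\ldots,A_d\subset\R^k$ in general position satisfy
$$
|F(A_1\times\cdots\times A_d)|=\Omega(n^{\beta-\eps}),
$$
where $\beta=4/3$ for $d=2$ and $\beta=3/2$ for $d\ge3$.\\
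(ii) We have
$$
F(x_1,\ldots,x_d)=L\big(p_1(x_1)\cdots p_d(x_d)\big),
$$
where $p_1,\ldots,p_d$ are polynomial maps into a $k$-dimensional algebraic submonoid of a finite-dimensional commutative algebra, and $L$ is linear.

For $k=m=1$ this is the dichotomy of Elekes and R\'onyai. For $k\ge2$, the theorems of Elekes--Szab\'o type describe the exceptional maps only up to multivalued algebraic changes of variables, and their explicit power savings tend to zero as $k$ grows.
\end{abstract}

\section{Introduction}

Let $f$ be a real polynomial in two variables, and let $A,B\subset\R$ have $n$ elements each. The theorem of Elekes and R\'onyai~\cite{ER} says that $|f(A\times B)|$ grows faster than linearly in $n$, unless $f=h(p(x)+q(y))$ or $f=h(p(x)q(y))$ with univariate polynomials $h,p,q$. Raz, Sharir, and Solymosi~\cite{RSS} obtained the lower bound $\Omega(n^{4/3})$, and Solymosi and Zahl~\cite{SZ} raised it to $\Omega(n^{3/2})$. The corresponding dichotomy with exponent $3/2$ is due to Raz, Sharir, and de Zeeuw~\cite{RSdZ} for three variables, and to Raz and Shem-Tov~\cite{RST} for any $d\ge3$. Much less is known when the variables are points of $\R^k$. See~\cite{NPVZ} for polynomial maps of pairs of planar points, and~\cite{dZ} for a survey.

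In this paper we find the special forms for vector variables, and show that all other maps expand with an exponent that does not depend on $k$. We need three definitions.

For a polynomial map $F:(\R^k)^d\to\R^m$ we write $F_i$ for the $m\times k$ matrix $\partial F/\partial x_i$. We call $F$ {\em non-degenerate} if each $F_i$ has rank $k$ at some point, and hence at almost every point.

A finite set $A\subset\R^k$ is {\em $(\Delta,\nu)$-general}, where $\nu\ge1$, if no nonzero polynomial of degree at most $\Delta$ vanishes at more than $\nu$ of its points. This is the general position of Elekes and Szab\'o~\cite{ESz}. On the line, every finite set is $(\Delta,\Delta)$-general.

Finally, let $E$ be a finite-dimensional commutative $\R$-algebra (all algebras are associative and unital). An {\em algebraic submonoid} of $E$ is an irreducible real algebraic set $M\subset E$ that contains $1$ and is closed under multiplication.

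\begin{thm}\label{main}
Let $d\ge2$ and let $F:(\R^k)^d\to\R^m$ be a non-degenerate polynomial map. Put $\beta=4/3$ if $d=2$, and $\beta=3/2$ if $d\ge3$. Exactly one of the following alternatives occurs.\\
(i) For every $\eps>0$ there are $\Delta,c>0$, depending only on $\eps,k,m,d$ and $\deg F$, such that all $(\Delta,\nu)$-general sets $A_1,\ldots,A_d\subset\R^k$ of size $n$ satisfy
$$
|F(A_1\times\cdots\times A_d)|\ge c\,\nu^{-3}n^{\beta-\eps}.
$$
(ii) There are a finite-dimensional commutative $\R$-algebra $E$, an algebraic submonoid $M\subset E$ of dimension $k$, polynomial maps $p_1,\ldots,p_d:\R^k\to M$, and a linear map $L:E\to\R^m$, such that
\begin{equation}\label{form}
F(x_1,\ldots,x_d)=L\big(p_1(x_1)\cdots p_d(x_d)\big).
\end{equation}
Moreover, in case (ii), for all $\eps,\Delta>0$ there is a $\nu$ such that, for arbitrarily large $n$, some $(\Delta,\nu)$-general sets of size $n$ satisfy $|F(A_1\times\cdots\times A_d)|\le n^{1+\eps}$.
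\end{thm}

The two classical forms, with $\deg h=e$, are instances of \eqref{form}. The additive one comes from $M=\{\exp(st)\mid s\in\R\}\subset\R[t]/(t^{e+1})$, and the multiplicative one from $M=\{(1,s,\ldots,s^e)\mid s\in\R\}\subset\R^{e+1}$. Our proof also gives a differential test for (ii), which yields the following statement about, for instance, matrices and quaternions.

\begin{cor}\label{noncomm}
Let $\R^k$ carry the structure of a non-commutative algebra. For every $\eps>0$ there are $\Delta,c>0$ such that all $(\Delta,\nu)$-general sets $A,B,C\subset\R^k$ of size $n$ satisfy
$$
|AB|\ge c\,\nu^{-3}n^{4/3-\eps}\qquad\text{and}\qquad|ABC|\ge c\,\nu^{-3}n^{3/2-\eps}.
$$
\end{cor}

\vspace{.3cm}
\noindent{\it Remark.} The closest earlier results count the points of a complex variety in a product of sets in general position. Elekes and Szab\'o~\cite{ESz} proved that a ternary relation admits a power saving unless it is in correspondence with the graph of an algebraic group. Bays and Breuillard~\cite{BB} showed that the group is commutative, and treated any number of factors. Chernikov, Peterzil, and Starchenko~\cite{CPS} obtained an explicit saving, of order $1/k$. These theorems apply to general relations, and not only to graphs of maps. For a graph, they identify $F$ up to multivalued algebraic substitutions, whereas \eqref{form} is a polynomial identity. We use none of them. We also make no general position assumption on the image of $F$.

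\paragraph{Sketch of Proof.}
Both exponents come from a single incidence bound, Lemma~\ref{count}, for $k$-dimensional manifolds in $\R^{2k}$. As in Solymosi and Tao~\cite{ST}, we iterate a polynomial partition of constant degree. Our manifolds need not be transversal, and general position is what controls the points on the partitioning hypersurfaces.

For $d\ge3$ we follow Raz and Shem-Tov~\cite{RST} and freeze all but three variables. If none of the resulting maps expands, then $F_j^{-1}F_i$ depends only on $x_i$ and $x_j$, and the variables can be separated as in~\cite{RSdZ,RST}. For $d=2$ we count the solutions of $F(u,y)=F(x,v)$, as in~\cite{RSS}, but we let $(u,v)$ index the manifolds, rather than $(u,x)$. With this pairing the degenerate case corresponds to Thomsen's closure condition from web geometry, which characterizes {\em commutative} groups. In both cases we arrive at a system of closed rational $1$-forms (Lemma~\ref{closed}).

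For $k=1$, the passage from such a system to a polynomial identity is carried out in~\cite{Tao,RST} by studying periods. We replace this step by linear algebra, of the kind familiar from Levi-Civita's functional equation. The vector fields dual to the forms preserve a finite-dimensional space of polynomials, and they generate the algebra $E$ (Lemma~\ref{normal}). The converse, Lemma~\ref{converse}, uses generic progressions, as in~\cite{BB}, followed by random sampling.

\vspace{.3cm}
\noindent{\it Remark.} New special forms appear already in the plane, such as complex multiplication and the multiplication $(st,\,st'+s't)$ of $\R[z]/(z^2)$. General position cannot be dropped. The Heisenberg product on $\R^3$ is not of the form \eqref{form}, by the argument of Section~\ref{sec:cor}, although it does not expand the integer box with sides $N,N,N^2$. Degenerate maps, such as the squared distance in the plane, are outside the scope of the theorem. We do not claim that the exponents are optimal; for $k=m=1$ the results cited above are stronger.

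\section{Proof of main result}

Unless we say otherwise, the word ``bounded'' and the constants in $O(\cdot)$ and $\Omega(\cdot)$ refer to quantities that depend only on $\eps,k,m,d$ and the degrees of the given maps. In particular they do not depend on $n$ or $\nu$. The standard facts that we need about semialgebraic sets are collected in the Appendix. We always take $\Delta$ larger than the (bounded) degrees of the auxiliary polynomials that occur.

\subsection{Four main lemmas}

Let $\Phi:(\R^k)^4\to\R^k$ be a polynomial map in the variables $u,v,x,y$. Denote by $\Reg(\Phi)$ the set of zeros of $\Phi$ at which all four matrices $\Phi_u,\Phi_v,\Phi_x,\Phi_y$ are invertible. This is an analytic manifold, and any three of the four variables are local coordinates on it. We put
$$
H=\Phi_v^{-1}\Phi_u,
$$
and we write $\partial H/\partial x$ for the derivative of $H$ on $\Reg(\Phi)$ in the coordinates $(u,v,x)$. The first lemma, proved in Section~\ref{sec:count}, contains all of the incidence geometry.

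\begin{lem}\label{count}
Let $Q$ be a union of connected components of $\Reg(\Phi)$. At least one of the following is true.\\
(i') For every $\eps>0$ there is a bounded $\Delta$ such that
$$
|Q\cap(U\times V\times X\times Y)|=O\big(\nu^2n^{2+\eps}|Y|^{2/3}\big)
$$
for all $(\Delta,\nu)$-general sets $U,V,X\subset\R^k$ of size $n$, and all $Y\subset\R^k$ with $|Y|\le n^{3/2}$.\\
(ii') The derivative $\partial H/\partial x$ vanishes identically on some component of $Q$.
\end{lem}

Let us say that $F:(\R^k)^d\to\R^m$ is {\em flat} if there are $k\times k$ matrices $R_1(x_1),\ldots,R_d(x_d)$ of real rational functions, with $\det R_i\not\equiv0$, such that
\begin{equation}\label{de}
F_1R_1(x_1)^{-1}=\cdots=F_dR_d(x_d)^{-1},
\end{equation}
and each of the $\R^k$-valued $1$-forms $\omega_i=R_i(x_i)\,dx_i$ is closed. Closedness is automatic when $k=1$. The second lemma, proved in Section~\ref{sec:closed}, turns alternative (ii') into flatness. We call a quadruple $(u,v,x,y)$ {\em diagonal} if $(u,y)=(x,v)$.

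\begin{lem}\label{closed}
A non-degenerate polynomial map $f:(\R^k)^d\to\R^k$ is flat in each of the following cases.\\
(a) $d\ge3$, and $f_j^{-1}f_i$ is independent of $x_l$ whenever $i,j,l$ are distinct.\\
(b) $d=2$, and, for $\Phi=f(u,y)-f(x,v)$, we have $\partial H/\partial x\equiv0$ near some diagonal point of $\Reg(\Phi)$.
\end{lem}

The third lemma integrates the system \eqref{de}, and the fourth constructs sets that do not expand. Their proofs occupy Sections~\ref{sec:normal} and~\ref{sec:converse}.

\begin{lem}\label{normal}
Every flat non-degenerate polynomial map $F:(\R^k)^d\to\R^m$, with $d\ge2$, satisfies alternative (ii) of Theorem~\ref{main}.
\end{lem}

\begin{lem}\label{converse}
Suppose that $F$ is non-degenerate and satisfies alternative (ii) of Theorem~\ref{main}, and let $\eps,\Delta>0$. There is a $\nu$ such that, for arbitrarily large $n$, there are $(\Delta,\nu)$-general sets $A_1,\ldots,A_d$ of size $n$ with $|F(A_1\times\cdots\times A_d)|\le n^{1+\eps}$.
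\end{lem}

\subsection{Proof of Theorem~\ref{main}}

Lemma~\ref{converse} gives the last assertion of the theorem, and shows that (i) and (ii) exclude each other. By Lemma~\ref{normal}, it remains to prove that a map $F$ which is not flat satisfies (i). Write $\mathbf A=A_1\times\cdots\times A_d$. We may assume that $n\ge2d\nu$, as otherwise the bound is trivial. By Lemma~\ref{sz}, a nonzero polynomial of bounded degree then vanishes on at most half of $\mathbf A$, and the same holds for products of fewer factors.

\paragraph{Reduction to $m=k$.}
Choose a point at which all the $F_i$ have rank $k$, and a linear map $\lambda:\R^m\to\R^k$ such that all the $\lambda F_i$ are invertible there. Then $f=\lambda\circ F$ is non-degenerate.

Suppose first that, for some $i\ne j$, the $m\times2k$ matrix $(F_i\mid F_j)$ has a minor of order $k+1$ that is not identically zero. Let $\delta$ be the product of this minor and $\det f_j$. Fix $z\in\R^m$ and all the variables other than $x_i,x_j$. The pairs $(x_i,x_j)$ with $F=z$ and $\delta\ne0$ lie on a manifold of dimension $k-1$, so their projection to the $x_i$-space has measure zero. By Theorem~\ref{semialg}, at most $\nu$ points $x_i\in A_i$ occur. Each occurs with $O(1)$ points $x_j$, since these are isolated solutions of $f=\lambda(z)$. Hence $n^d/2\le|F(\mathbf A)|\cdot O(\nu n^{d-2})$, which is stronger than (i).

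Otherwise, the matrices $F_i$ have the same column space at almost every point, and so $F_i=F_jf_j^{-1}f_i$. Thus \eqref{de} for $f$ would imply \eqref{de} for $F$, and therefore $f$ is not flat. Since $|F(\mathbf A)|\ge|f(\mathbf A)|$, it suffices to treat $f$.

\paragraph{The case $d\ge3$.}
By Lemma~\ref{closed}(a), after renumbering the variables, $f_2^{-1}f_1$ depends on $x_3$. Write $(u,v,x,w)$ for $(x_1,x_2,x_3,(x_4,\ldots,x_d))$. Multiply $\det f_1\det f_2\det f_3$ by the numerator of a nonzero entry of $\partial(f_2^{-1}f_1)/\partial x$. By Lemma~\ref{sz} we can fix $w\in A_4\times\cdots\times A_d$ so that this product remains a nonzero polynomial in $u,v,x$.

Apply Lemma~\ref{count} to $\Phi=f(u,v,x,w)-y$ and $Q=\Reg(\Phi)$. Here $H=f_2^{-1}f_1$ is a rational function of $u,v,x$ that depends on $x$, so (ii') fails. Let $Y=f(A_1\times A_2\times A_3\times\{w\})$. If $|Y|>n^{3/2}$, we are done. If not, then, since at least half of the triples in $A_1\times A_2\times A_3$ give points of $Q$,
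$$
n^3/2=O\big(\nu^2n^{2+\eps}|Y|^{2/3}\big).
$$
So $|f(\mathbf A)|\ge|Y|=\Omega(\nu^{-3}n^{3/2-3\eps/2})$, and (i) follows after renaming $\eps$.

\paragraph{The case $d=2$.}
Let $\Phi=f(u,y)-f(x,v)$, and let $Q$ be the union of those components of $\Reg(\Phi)$ that contain a diagonal point. By Lemma~\ref{closed}(b), alternative (ii') fails for $Q$.

At least $n^2/2$ points of $\mathbf A$ lie in $\mathcal O=\{\det f_1\det f_2\ne0\}$, and each level set $\mathcal O\cap f^{-1}(z)$ has $O(1)$ connected components. By the Cauchy--Schwarz inequality, there are $\Omega(n^4/|f(\mathbf A)|)$ pairs of points $(u,y),(x,v)\in\mathbf A$ that lie in the same component of a level set. Each such pair gives a point of $Q$, as we see by moving $(x,v)$ to $(u,y)$ within the component. We apply (i') with $U=X=A_1$ and $V=Y=A_2$, and get
$$
n^4/|f(\mathbf A)|=O(\nu^2n^{8/3+\eps}).
$$
This is (i), and the theorem is proved. \hfill$\qed$

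\subsection{Proof of Corollary~\ref{noncomm}}\label{sec:cor}

The proof above shows that (ii) is equivalent to flatness. The map $F=x_1\cdots x_d$ is non-degenerate, and $F_2^{-1}F_1$ sends $\xi$ to $x_1^{-1}\xi x_2$. Suppose that $F$ is flat. Fixing a generic $x_2$ in $R_1=R_2F_2^{-1}F_1$, we see that $\omega_1$ is a constant invertible matrix times $x_1^{-1}dx_1$. So the latter form is closed. But at the unit element its exterior derivative takes the value $\eta\xi-\xi\eta$ on the pair $(\xi,\eta)$, and the algebra is not commutative. Hence (i) holds. \hfill$\qed$

\section{Proof of Lemma~\ref{count}}\label{sec:count}

Assume that (ii') fails, and that $Y\ne\emptyset$. For $(u,v)\in\R^{2k}$ put
$$
\gamma_{uv}=\{(x,y)\in\R^{2k}\mid(u,v,x,y)\in Q\}.
$$
This is a semialgebraic set of dimension at most $k$ and of bounded complexity. Note that any three of the variables determine the fourth on $Q$ up to $O(1)$ choices, because the choices are isolated.

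\subsection{Pairs of incidences}

Let $\Xi$ be the set of all $(u,v,x,x')\in\R^{4k}$ for which there are $y,y'$ such that $(u,v,x,y)$ and $(u,v,x',y')$ are points of $Q$ with the same value of $H$.

The set $\Xi$ has measure zero. Indeed, $Q$ is covered by countably many graphs of analytic maps $y=\varphi(u,v,x)$, each defined on a product of three balls. If $\Xi$ had positive measure, then for two such maps the equation
$$
H(u,v,x,\varphi(u,v,x))=H(u,v,x',\psi(u,v,x'))
$$
would hold on a set of positive measure, and hence on its whole (convex) domain. Then $\partial H/\partial x$ would vanish on a nonempty open subset of $Q$, and, being analytic, on a component of $Q$.

By Theorem~\ref{semialg}, $\Xi$ lies in the zero set of a nonzero polynomial $P(u,v,x,x')$ of bounded degree. Let $P_0(u,v,x)$ be a nonzero coefficient of $P$, regarded as a polynomial in $x'$. By Lemma~\ref{sz}, only $O(\nu n^2)$ points of $Q\cap(U\times V\times X\times Y)$ satisfy $P_0=0$. We discard them, and denote the set of the remaining points by $\I$. For $S\subset X\times Y$, let $\I(S)$ consist of the members of $\I$ with $(x,y)\in S$.

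\begin{clm}\label{cs}
If at most $\ell$ different pairs $(u,v)$ occur in a set $\mathcal J\subset\I(S)$, then
$$
|\mathcal J|^2=O\big(\nu\ell\,(|S|^2+|\I(S)|)\big).
$$
\end{clm}

\begin{proof}
By the Cauchy--Schwarz inequality, it is enough to show that there are $O(\nu(|S|^2+|\I(S)|))$ ordered pairs $(u,v,x,y)$, $(u,v,x',y')$ of members of $\I(S)$.

Consider first the pairs at which $H$ takes the same value. Given the first member, $x'$ is a zero of $P(u,v,x,\cdot)$, which is a nonzero polynomial. This leaves at most $\nu$ choices for $x'$, and then $O(1)$ for $y'$. So there are $O(\nu|\I(S)|)$ pairs of this kind.

For the other pairs, fix $(x,y),(x',y')\in S$. Let $\Sigma$ be the set of all $(u,v)\in\R^{2k}$ such that both quadruples lie in $Q$ and have different values of $H$. Near a point of $\Sigma$, each of the equations $\Phi(u,v,x,y)=0$ and $\Phi(u,v,x',y')=0$ defines $v$ as an analytic function of $u$. The derivatives of these functions are the two values of $-H$. So the functions are different, and they agree only on a set of measure zero. It follows that the projection of $\Sigma$ to the $u$-space has measure zero. By Theorem~\ref{semialg} it contains at most $\nu$ points of $U$, and each of them admits $O(1)$ choices of $v$. This gives $O(\nu|S|^2)$ pairs.
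\end{proof}

\subsection{Incidences on a hypersurface}

Let $g(x,y)$ be a nonzero polynomial of bounded degree, with zero set $Z(g)\subset\R^{2k}$. We say that $(u,v)$ is {\em $g$-singular} if the projection of $\gamma_{uv}\cap Z(g)$ to the $x$-space has nonempty interior.

\begin{clm}\label{wall}
At most $2\nu n$ pairs in $U\times V$ are $g$-singular. For every other pair, $\gamma_{uv}\cap Z(g)$ contains $O(\nu)$ points of $X\times Y$.
\end{clm}

\begin{proof}
Since $(v,x,y)$ are local coordinates on $Q$, the equation $g(x,y)=0$ defines a subset of $Q$ of measure zero. Since $(u,v,x)$ are local coordinates too, the projection of this subset to the $(u,v,x)$-space has measure zero. By Fubini's theorem, so does the set of $g$-singular pairs. This set is semialgebraic of bounded complexity, so Theorem~\ref{semialg} and Lemma~\ref{sz} give the first assertion. If $(u,v)$ is not $g$-singular, then Theorem~\ref{semialg} leaves at most $\nu$ choices for $x\in X$, each with $O(1)$ choices for $y$.
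\end{proof}

\subsection{The partition}

Let $D\ge2$ be an integer, to be chosen shortly, and put $b=D^k$. By Theorem~\ref{partition} there is a bounded $C_0\ge1$, independent of $D$ and $\eps$, with the following property. For every finite $S\subset\R^{2k}$ there is a nonzero polynomial $g_S$ of degree at most $D$ such that $S\setminus Z(g_S)$ splits into at most $C_0b^2$ parts, each part has at most $C_0|S|/b^2$ points, and each $\gamma_{uv}$ meets at most $C_0b$ parts. We fix a bounded $D$ with $C_0\le b^{\eps}$.

Put
$$
r=|Y|^{2/3},\qquad N=|X\times Y|=nr^{3/2},\qquad B=n^{2+\eps}r,\qquad I=|\I|,
$$
and note that $1\le r\le n$. Our goal is $I=O(\nu^2B)$. Let $J\ge0$ be the least integer with $b^J\ge r$. Then $b^J=O(r)$ and $C_0^J=O(n^\eps)$.

We build a tree of depth $J$. Its root is $X\times Y$, and the children of a node $S$ of depth less than $J$ are the parts of $S\setminus Z(g_S)$. We call the nodes of depth $J$ {\em final}, and for every other node we put $Z_S=S\cap Z(g_S)$. The final nodes and the sets $Z_S$ form a partition of $X\times Y$. Let $\ell(S)$ be the number of pairs $(u,v)\in U\times V$ for which $\gamma_{uv}$ meets $S$. At depth $j$ there are at most $(C_0b^2)^j$ nodes, each has at most $(C_0/b^2)^jN$ points, and each $\gamma_{uv}$ meets at most $(C_0b)^j$ of them. Summing over $j$, we obtain
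\begin{equation}\label{tree}
\#\{\text{nodes}\}=O(n^\eps r^2),\qquad
\sum_S\ell(S)=O(B),\qquad
\sum_{S\text{ final}}|S|^2=O(n^\eps N^2/r^2)=O(B).
\end{equation}

We split $\I$ into three parts. By Claim~\ref{cs}, the Cauchy--Schwarz inequality, and \eqref{tree}, the final nodes contribute
$$
\sum_{S\text{ final}}|\I(S)|=O\Big(\sqrt{\nu B(B+I)}\Big).
$$
By Claim~\ref{wall}, the members of the sets $\I(Z_S)$ for which $(u,v)$ is not $g_S$-singular contribute $O(\nu\sum_S\ell(S))=O(\nu B)$. To the remaining members of $\I(Z_S)$ we apply Claim~\ref{cs} with $\ell=2\nu n$. Their total number is
$$
O\Big(\nu\sqrt n\sum_S\big(|Z_S|+\sqrt{|\I(Z_S)|}\big)\Big)
=O\Big(\nu\sqrt n\,N+\nu\sqrt{n^{1+\eps}r^2I}\Big).
$$
Since $r\le n$, we have $\sqrt n\,N\le B$ and $n^{1+\eps}r^2\le B$. The three estimates add up to
$$
I=O\big(\nu B+\nu\sqrt{BI}\big),
$$
and hence $I=O(\nu^2B)$. The $O(\nu n^2)$ discarded points are absorbed in this bound, so (i') holds. \hfill$\qed$

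\section{Proof of Lemma~\ref{closed}}\label{sec:closed}

Once the matrices $R_i$ are known to be rational, it suffices to verify \eqref{de} and $d\omega_i=0$ near a single point.

\subsection{Three or more variables}

Fix a point $a=(a_1,\ldots,a_d)$ at which all the $f_i$ are invertible. By assumption $H_{ij}=f_j^{-1}f_i$ is a function of $(x_i,x_j)$ only. For distinct $i,j,l$ we have
\begin{equation}\label{cocycle}
H_{ij}(x_i,x_j)=H_{jl}(x_j,x_l)^{-1}H_{il}(x_i,x_l).
\end{equation}
Define
$$
R_i(x_i)=f_l(a)H_{il}(x_i,a_l),\qquad l\ne i.
$$
This is a rational matrix, invertible at $a_i$. It does not depend on the choice of $l$, as we see by putting $x_j=a_j$ and $x_l=a_l$ in \eqref{cocycle}. Putting only $x_l=a_l$ in \eqref{cocycle}, we get $H_{ij}=R_j^{-1}R_i$, which is \eqref{de}.

Let $W$ be the common value of the matrices $f_iR_i^{-1}$. Then $df=W(\omega_1+\cdots+\omega_d)$. So, near $a$, the form $\sum_i\omega_i$ vanishes on the level sets of $f$, and therefore so does $\sum_id\omega_i$. Given $\xi_1,\eta_1\in\R^k$, we can complete them to tangent vectors of a level set of the shape
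$$
\xi=(\xi_1,\xi_2,0,0,\ldots,0),\qquad\eta=(\eta_1,0,\eta_3,0,\ldots,0),
$$
because $f_2$ and $f_3$ are invertible. Then $0=\sum_id\omega_i(\xi_i,\eta_i)=d\omega_1(\xi_1,\eta_1)$. Thus $\omega_1$ is closed, and by symmetry so are the other forms.

\subsection{Two variables}

Let the diagonal point be given by $(u,y)=(x,v)=a=(a_1,a_2)$. Near $a$, both $(f,x_1)$ and $(f,x_2)$ are systems of coordinates on $\R^{2k}$. So we can write
$$
f_1=\sigma_1(f,x_1),\qquad f_2=\sigma_2(f,x_2),
$$
with invertible analytic matrices $\sigma_1,\sigma_2$. On $\Reg(\Phi)$ put $z=f(u,y)=f(x,v)$. Near the diagonal point $(u,v,z)$ are coordinates, and
$$
H=-\sigma_2(z,v)^{-1}\sigma_1(z,u).
$$
The assumption says that this matrix does not depend on $z$. Put $R_i(x_i)=\sigma_i(f(a),x_i)$. Then $\sigma_2(z,v)^{-1}\sigma_1(z,u)=R_2(v)^{-1}R_1(u)$, that is,
$$
\sigma_1(z,u)R_1(u)^{-1}=\sigma_2(z,v)R_2(v)^{-1}.
$$
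Both sides are therefore equal to a matrix $W(z)$ that depends on $z$ alone. Hence $f_i=W(f)R_i(x_i)$ near $a$, which gives \eqref{de}. Substituting $x_2=a_2$, or $x_1=a_1$, in $f_2^{-1}f_1=R_2(x_2)^{-1}R_1(x_1)$ shows that $R_1$ and $R_2$ are rational.

The form $\theta=W(z)^{-1}dz$ satisfies $f^*\theta=\omega_1+\omega_2$, and so $f^*d\theta=d\omega_1+d\omega_2$. Evaluating this on the vectors $(\xi,0)$ and $(0,\eta)$ gives $d\theta(f_1\xi,f_2\eta)=0$. As $f_1$ and $f_2$ are invertible, $d\theta=0$. Thus $d\omega_1+d\omega_2=0$, and the two terms vanish separately, since they involve different differentials. \hfill$\qed$

\section{Proof of Lemma~\ref{normal}}\label{sec:normal}

Fix a point $a=(a_1,\ldots,a_d)$ at which all the $R_i$ are defined and invertible. Since $\omega_i$ is closed, near $a_i$ we have $\omega_i=d\tau_i$, where $\tau_i=(\tau_i^1,\ldots,\tau_i^k)$ is a system of analytic coordinates with $\tau_i(a_i)=0$. The vector fields $D_i^s=\partial/\partial\tau_i^s$ are the columns of $R_i^{-1}$, so they are rational. All $dk$ of them commute, and \eqref{de} says that $D_i^sF=D_j^sF$. By induction on the degree,
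\begin{equation}\label{swap}
q(D_i)F=q(D_j)F\qquad\text{for all }q\in\R[t_1,\ldots,t_k]\text{ and all }i,j,
\end{equation}
where $q(D_i)=q(D_i^1,\ldots,D_i^k)$. The polynomials $q$ with $q(D_1)F=0$ form an ideal. We let $E$ be the quotient of $\R[t_1,\ldots,t_k]$ by this ideal, and we define a linear map $L:E\to\R^m$ by
$$
L(q)=\big(q(D_1)F\big)(a).
$$

Let $V_i$ be the span of all polynomials in $x_i$ that are obtained from a component of $F$ by fixing the other variables. This space is finite-dimensional. Since $F$ is polynomial, we get the same span if the other variables are only taken near $a$. Moreover, the derivatives of a component of $F$ with respect to the other variables also lie in $V_i$, as functions of $x_i$. Choosing $j\ne i$ and using $D_i^sF=D_j^sF$, we conclude that
$$
D_i^sV_i\subset V_i .
$$
By \eqref{swap}, $q(D_i)$ annihilates $V_i$ if and only if $q=0$ in $E$. So $E$ acts faithfully on $V_i$, and in particular $E$ is finite-dimensional.

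\begin{clm}\label{pairing}
The pairing $\langle q,\varphi\rangle=(q(D_i)\varphi)(a_i)$ between $E$ and $V_i$ is perfect.
\end{clm}

\begin{proof}
If $\langle q,\varphi\rangle=0$ for all $q$, then the Taylor series of $\varphi$ at $a_i$ vanishes, so $\varphi=0$. Suppose that $\langle q,\varphi\rangle=0$ for all $\varphi\in V_i$. Then $\langle q',q(D_i)\varphi\rangle=\langle q,q'(D_i)\varphi\rangle=0$ for all $q'$ and $\varphi$. By the first part, $q(D_i)$ annihilates $V_i$, so $q=0$ in $E$.
\end{proof}

By Claim~\ref{pairing}, for every $x_i\in\R^k$ there is a unique $p_i(x_i)\in E$ such that
$$
\langle p_i(x_i),\varphi\rangle=\varphi(x_i)\qquad\text{for all }\varphi\in V_i.
$$
The map $p_i$ is polynomial, because the members of $V_i$ are. For $\tau\in\R^k$ write $\tau\cdot t=\sum_s\tau^st_s\in E$. Taylor's formula in the coordinates $\tau_i$ shows that
\begin{equation}\label{exp}
p_i(x_i)=\exp(\tau_i(x_i)\cdot t)\qquad\text{near }a_i.
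\end{equation}
Taylor's formula for $F$ in all the coordinates $\tau_1,\ldots,\tau_d$, together with \eqref{swap}, gives
$$
F(x_1,\ldots,x_d)=L\Big(\prod_{i=1}^d\exp(\tau_i(x_i)\cdot t)\Big)=L\big(p_1(x_1)\cdots p_d(x_d)\big)
$$
near $a$. The two outer expressions are polynomials, so \eqref{form} holds everywhere.

Finally, let $M\subset E$ be the Zariski closure of the group $\{\exp(\tau\cdot t)\mid\tau\in\R^k\}$. It contains $1$ and is closed under multiplication. By \eqref{exp} and analytic continuation, a polynomial on $E$ vanishes on this group if and only if it vanishes on $p_i(\R^k)$. Hence $M$ is the Zariski closure of $p_i(\R^k)$, for each $i$. So $M$ is irreducible and $\dim M\le k$. By \eqref{form} and non-degeneracy, the derivative of $p_i$ has rank $k$ somewhere, and therefore $\dim M=k$. \hfill$\qed$

\section{Proof of Lemma~\ref{converse}}\label{sec:converse}

Let $G$ be the set of elements of $M$ that are invertible in $E$. For $g\in G$, the set $gM$ is an algebraic subset of $M$ of dimension $k$. So $gM=M$, and $g^{-1}\in M$. Thus $G$ is a closed subgroup of $E^\times$. As $M\setminus G$ is a proper algebraic subset of $M$, it has dimension less than $k$, and $G$ is a commutative Lie group of dimension $k$.

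The derivative of $p_i$ has rank $k$ almost everywhere, because $F$ is non-degenerate. So we can choose $a_i\in\R^k$ such that $p_i$ maps a neighborhood of $a_i$ diffeomorphically onto an open subset of $G$. Fix a basis of $E$. Let $K\subset\R$ be a countable field that contains the structure constants of $E$, the coefficients of the maps $p_i$, and the coordinates of the points $a_i$.

We may assume that $\Delta$ is an integer. Put $T=\binom{\Delta+k}{k}$, choose an integer $\rho$ with $\rho<(1+\eps)(\rho-T-1)$, and put $\nu=\rho T+1$. Let $N$ be large, and write $[N]=\{1,\ldots,N\}$.

\begin{clm}\label{sample}
There is a set $\Lambda\subset[N]^\rho$ with $|\Lambda|\ge N^{\rho-T-1}/2$ that has at most $\nu$ points in every linear subspace of dimension at most $T$.
\end{clm}

\begin{proof}
Keep each point of $[N]^\rho$ independently with probability $N^{-T-1}$. It suffices to consider the at most $N^{\rho T}$ subspaces spanned by $T$ points of $[N]^\rho$, with repetitions allowed. Each contains at most $N^T$ points of $[N]^\rho$, so it retains $\nu$ or more of them with probability at most $N^{-\nu}$. The probability that this happens for some subspace is at most $1/N$. By Chebyshev's inequality, the bound on $|\Lambda|$ holds with probability tending to $1$.
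\end{proof}

For $g=(g_1,\ldots,g_\rho)\in G^\rho$ and $w\in\Z^\rho$ write $g^w=g_1^{w_1}\cdots g_\rho^{w_\rho}$. If $w^{(1)},\ldots,w^{(s)}\in\Z^\rho$ are linearly independent, then the homomorphism $g\mapsto(g^{w^{(1)}},\ldots,g^{w^{(s)}})$ is a submersion from $G^\rho$ to $G^s$. The coordinates of almost every point of $G^s$ have transcendence degree at least $sk$ over $K$, since locally some $sk$ of them form a chart. Hence, for almost every $g$, all these tuples have transcendence degree at least $sk$. In particular, the elements $g^w$ are distinct.

Choose such a $g$ so close to the identity that, for all $i$ and all $w\in[N]^\rho$, there is a point $a_i(w)$ near $a_i$ with $p_i(a_i(w))=p_i(a_i)g^w$. Put
$$
A_i=\{a_i(w)\mid w\in\Lambda\},\qquad n=|\Lambda|.
$$

Suppose that a nonzero polynomial of degree at most $\Delta$ vanishes at $a_i(w^{(1)}),\ldots,a_i(w^{(s)})$, where the $w^{(j)}$ are linearly independent. These points have transcendence degree at least $sk$ over $K$, since the $g^{w^{(j)}}$ are polynomials in them with coefficients in $K$. After adjoining to $K$ the $T$ coefficients of the polynomial, their transcendence degree is at most $s(k-1)$. So $s\le T$. By Claim~\ref{sample}, each $A_i$ is $(\Delta,\nu)$-general.

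On the other hand, by \eqref{form}, the value $F(a_1(w^{(1)}),\ldots,a_d(w^{(d)}))$ depends only on $w^{(1)}+\cdots+w^{(d)}$. Therefore
$$
|F(A_1\times\cdots\times A_d)|\le(dN)^\rho\le n^{1+\eps}
$$
for all large $N$, by the choice of $\rho$. \hfill$\qed$

\appendix

\section{Tools from real algebraic geometry}

The {\em complexity} of a semialgebraic set is a common bound on the number of variables and on the number and degrees of the polynomials in a description of the set. For the next theorem see~\cite{BPR}.

\begin{thm}[Semialgebraic sets]\label{semialg}
A set defined by a first-order formula of bounded length, in polynomials of bounded degree, is semialgebraic of bounded complexity. Such a set has boundedly many connected components, each semialgebraic of bounded complexity. If it has empty interior, then it is contained in the zero set of a nonzero polynomial of bounded degree.
\end{thm}

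The next statement combines the partitioning theorem of Guth and Katz~\cite{GK} with the bound of Barone and Basu~\cite{BaBa}; see also~\cite{ST}.

\begin{thm}[Polynomial partitioning]\label{partition}
For every finite $S\subset\R^q$ and every $D\ge1$ there is a nonzero polynomial $g$ of degree at most $D$ such that $\R^q\setminus Z(g)$ has $O_q(D^q)$ connected components, each containing $O_q(|S|/D^q)$ points of $S$. A real algebraic set of dimension at most $k$, defined by polynomials of degree at most $e$, meets $O_{q,e}(D^k)$ of these components.
\end{thm}

The last assertion also applies to a semialgebraic set of dimension at most $k$ and of bounded complexity. Indeed, by Theorem~\ref{semialg}, any $k+1$ coordinates satisfy a nontrivial equation of bounded degree on such a set, and these equations define an algebraic set of dimension at most $k$.

\begin{lem}[Schwartz--Zippel bound]\label{sz}
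Let $A_1,\ldots,A_s\subset\R^k$ be $(\Delta,\nu)$-general sets of size $n$. A nonzero polynomial on $(\R^k)^s$ of degree at most $\Delta$ has at most $s\nu n^{s-1}$ zeros in $A_1\times\cdots\times A_s$.
\end{lem}

\begin{proof}
For $s=1$ this is the definition. For $s>1$, expand the polynomial in $x_s$ and choose a nonzero coefficient. By induction, this coefficient vanishes for at most $(s-1)\nu n^{s-2}$ choices of $x_1,\ldots,x_{s-1}$. Each of these extends to at most $n$ zeros, and each other choice extends to at most $\nu$ zeros.
\end{proof}

\end{document}
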